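\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\hA}{\hat{A}}
\newcommand{\uH}{\underline{H}}
\newcommand{\hh}{[\![h]\!]}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Quantized abelian varieties and curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

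\begin{document}

\begin{abstract}
We classify coherent modules, with $h$ inverted, over the Moyal quantization of a very general constant Poisson bracket on an abelian variety $A$. Their derived category is equivalent to the category of complexes with support of dimension $\le 1$ on the dual abelian variety over $\C(\!(h)\!)$, and the equivalence preserves semistability. We deduce that every semistable bundle of slope $g-1$ on a curve of genus $g$ acquires a theta divisor after quantization, and that a divisor class on $A$ comes from a quantizable torsion sheaf exactly when the dual curve class is effective.
\end{abstract}

\maketitle

\centerline{\sc Introduction}

\medskip

Let $A$ be a complex abelian variety of dimension $g\ge 2$. Every bivector $\Pi\in H^0(A,\bigwedge^2T_A)$ is Poisson, and the Moyal product on $\OO_A\hh$ gives a deformation quantization $\cA_\Pi$ of it. Few coherent sheaves survive this deformation: for $\Pi\neq 0$, neither skyscraper sheaves nor ample line bundles do. Polishchuk \cite[Cor.\ 2.2.3]{P}, building on \cite{PT}, showed that the Fourier-Mukai transform of any complex supported on a curve in the dual variety $\hA$ does survive. He conjectured a converse for the NC-smooth thickening of $A$. He also asked whether quantizability of the theta divisor along a generic $\Pi$ characterizes Jacobians, and proved that it forces the Andreotti-Mayer condition \cite[Sec.\ 2.3]{P}.

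The goal of this paper is to describe the whole category of quantized sheaves. Under the identification $H^0(A,\bigwedge^2T_A)=H^2(\hA,\OO)$, the complex conjugate of $\Pi$ is a holomorphic $2$-form $\sigma_\Pi$ on $\hA$. Let $d(\Pi)\ge 1$ be the largest dimension of a subvariety of $\hA$ on which $\sigma_\Pi$ vanishes. One has $d(\Pi)=1$ for very general $\Pi$ on any $A$, and for every $\Pi$ of rank $2$ on a simple $A$ (see Prop.\ \ref{d=1-prop}).

Set $K=\C(\!(h)\!)$. We denote by $\Coh(A,\Pi)_K$ and $D^b(A,\Pi)_K$ the abelian and the derived category of coherent $\cA_\Pi$-modules with $h$ inverted. Let $D^b_{\le 1}(\hA_K)$ be the category of bounded coherent complexes with support of dimension $\le 1$ on the variety $\hA_K=\hA\times_\C K$.

\medskip

\noindent
{\bf Theorem A}.
{\it Assume that $d(\Pi)=1$. Then the Fourier-Mukai transform deforms to a $K$-linear exact equivalence
$$\Phi_\Pi:D^b_{\le 1}(\hA_K)\xrightarrow{\ \sim\ } D^b(A,\Pi)_K.$$
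The object $\Phi_\Pi(X)$ lies in $\Coh(A,\Pi)_K$ if and only if $X$ has cohomology only in degrees $-1$ and $0$, every subsheaf of $\uH^{-1}X$ has $\chi\le 0$, and every nonzero quotient of $\uH^0X$ has $\chi>0$.}

\medskip

This is proved in Theorems \ref{equiv-thm} and \ref{heart-thm}. The source of $\Phi_\Pi$ involves neither a deformation nor a twist. Thus, all the quantizations with $d(\Pi)=1$ have the same category $\Coh(A,\Pi)_K$, up to a noncanonical equivalence. Whatever the value of $g$, the functor $\Phi_\Pi$ behaves like the Fourier-Mukai transform of an elliptic curve (see Sec.\ \ref{stab-sec} for the definition of slopes).

\medskip

\noindent
{\bf Theorem B}.
{\it Assume that $d(\Pi)=1$. Up to a shift, $\Phi_\Pi$ identifies semistable sheaves of dimension $\le 1$ and slope $\mu$ on $\hA_K$ with semistable modules of slope $-1/\mu$. In particular, the simple modules of rank $0$ correspond bijectively to the stable one-dimensional sheaves with $\chi=0$.}

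\medskip

Nothing of the kind holds before quantization. Raynaud \cite{Raynaud} found semistable bundles $E$ with $\chi(E)=0$ on a curve $C$ that have no theta divisor, i.e., $H^0(C,E\otimes\xi)\neq 0$ for all $\xi$ in the Jacobian. Their transforms have two cohomology sheaves of positive rank. Part (i) of the next result says that quantization removes this phenomenon.

\medskip

\noindent
{\bf Theorem C}.
{\it Assume that $d(\Pi)=1$.

\noindent
(i) Let $G$ be a semistable one-dimensional sheaf on $\hA$ with $\chi(G)=0$. Then every quantization of the Fourier-Mukai transform of $G$ is concentrated in one degree and, modulo $h$-torsion, is supported on a divisor.

\noindent
(ii) A divisor class on $A$ is the first Chern class of a quantizable torsion sheaf if and only if the dual curve class on $\hA$ is effective. For a principal polarization $\theta$ this happens if and only if $(A,\theta)$ is a product of Jacobians.}

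\medskip

These are Theorems \ref{theta-thm} and \ref{class-thm}. Part (ii) answers the question from \cite{P} mentioned above, and shows that on a simple abelian variety one decomposable bivector is enough. Conjecture A of \cite{P} follows as a by-product (see Cor.\ \ref{NC-cor}). For arbitrary $\Pi$ we determine the classes of quantizable objects in $K_0(A)$ and show that a nonzero quantizable sheaf has support of codimension at most $d(\Pi)$ (see Theorem \ref{general-thm}). Inverting $h$ in Theorem A is necessary, even for flat modules (see Sec.\ \ref{example-sec}).

Our main tool is the theorem of Ben-Bassat, Block and Pantev \cite{BBP}, preceded by Toda's first order version \cite{Toda}, that $\cA_\Pi$ is Fourier-Mukai dual to a formal gerbe on $\hA$. It is remarked in the introduction to \cite{BBP} that sheaves on this gerbe must have isotropic support. We prove this for flat modules, trivialize the gerbe on all curves simultaneously, and then locate the standard t-structure. The last step is a tilting argument in the sense of \cite{HRS}. Tilts of the same shape occur for noncommutative two-tori in \cite{PS} and \cite{P-tori}. The method of passing to the general fiber of a formal deformation in order to simplify a category is that of Huybrechts, Macr\`i and Stellari \cite{HMS}, and the independence of $\Pi$ resembles Verbitsky's result \cite{Verb} on general K3 surfaces and tori. The closest classical statement is due to Chen \cite{Chen}, who matches extremal generic vanishing sheaves of dimension $1$ and of codimension $1$. That correspondence omits the sheaves without a theta divisor.

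\bigskip

\noindent
{\it Conventions and notations}. We set $R=\C\hh$ and denote the Fourier-Mukai transform \cite{Mukai} by $F:D^b(\hA)\to D^b(A)$. Characteristic classes are taken in rational cohomology. The induced map on cohomology, also denoted by $F$, sends $H^{2g-2k}(\hA,\Q)$ isomorphically onto $H^{2k}(A,\Q)$. We write $\uH^i$ for cohomology sheaves and $F^i$ for $\uH^i\circ F$, and similarly for other functors. Quantized sheaves are considered in the analytic topology, which by GAGA makes no difference (see \cite[Sec.\ 2.7]{KS}). ``Flat'' always means flat over $R$.

\section{Quantized Fourier transform and isotropic subvarieties}

\subsection{Coherent modules and general fibers}\label{modules-sec}

We use two kinds of deformed sheaves. The first are left modules over $\cA_\Pi=(\OO_A\hh,*)$, where
$$f_1*f_2=m\circ\exp\Bigl(\frac h2\sum_{i,j}\Pi_{ij}\,\partial_i\otimes\partial_j\Bigr)(f_1\otimes f_2).$$
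Here $m$ is the usual product and $(\partial_i)$ is a basis of constant vector fields. We denote by $\Coh(A,\Pi)$ the category of coherent modules and by $D^b(A,\Pi)$ the bounded derived category of complexes with coherent cohomology.

For the second kind, let $B=(B_{ijk})$ be a \v Cech $2$-cocycle of $\OO_{\hA}$ on a finite Stein cover $\cU=(U_i)$. A {\it $B$-twisted module} is a collection of $\OO_{U_i}\hh$-modules $G_i$ with isomorphisms $\phi_{ij}:G_j\to G_i$ on the overlaps, such that
$$\phi_{ij}\phi_{jk}=\exp(hB_{ijk})\,\phi_{ik}.$$
The corresponding categories $\Coh(\hA,B)$ and $D^b(\hA,B)$ depend, up to equivalence, only on the cohomology class of $B$. By GAGA and Grothendieck's existence theorem, $D^b(\hA,0)$ is the bounded coherent derived category of the scheme $\hA_R$.

Both kinds are modules over DQ-algebroids, so the results of \cite[Ch.\ 1, 2]{KS} apply. A coherent module $M$ is $h$-adically complete, and giving $M$ is the same as giving the adic system $(M/h^nM)$. The support of $M$ equals that of $M/hM$ (Nakayama's lemma). The $h$-torsion of $M$ is coherent and, by compactness, is killed by a power of $h$.

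For a complex $M$ of either kind we set $M_0=M\otimes^L_R\C$. This is an ordinary coherent complex on $A$ or on $\hA$. We call $M\in D^b(A,\Pi)$ a {\it quantization} of $M_0$, and we say that $E\in D^b(A)$ is {\it quantizable} if it has a quantization.

The subscript $K$ on any of these categories means that we tensor the groups of morphisms with $K$ over $R$. Equivalently, we take the quotient by the objects with $h$-torsion cohomology (cf.\ \cite{HMS}). The standard t-structure descends to $D^b(A,\Pi)_K$ and has heart $\Coh(A,\Pi)_K$, and similarly on $\hA$. Every object of the heart is represented by a flat module, which we call a {\it lattice} in it. If $M$ is killed by $h$ then $M_0$ has zero class in $K_0$. Hence, for any complex $M$, the class $[M_0]$ depends only on the image of $M$ after inverting $h$. We define $\rk M$, $c_1(M)$ and $\ch(M)$ using this class.

\begin{lem}\label{Nak-lem}
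(i) If $\uH^i(M_0)$ vanishes on an open set, then on this set $\uH^i(M)=0$ and $\uH^{i+1}(M)$ is flat. In particular, if $M_0$ is a sheaf then $M$ is a flat module.

\noindent
(ii) Let $M$ and $M'$ be lattices in the same nonzero object. Then they have the same support, and there is a nonzero map $M_0\to M'_0$.
\end{lem}

\begin{proof}
(i) Apply Nakayama's lemma to the exact sequence
\begin{equation}\label{red-seq}
0\to \uH^i(M)/h\uH^i(M)\to \uH^i(M_0)\to\ker\bigl(h:\uH^{i+1}(M)\to\uH^{i+1}(M)\bigr)\to 0.
\end{equation}

\noindent
(ii) Clearing denominators, we get embeddings $f:M\to M'$ and $M'\to M$, so the supports agree. Since $M'$ is complete, there is a largest $n$ with $f(M)\subset h^nM'$. Then $h^{-n}f$ is nonzero modulo $h$.
\end{proof}

\subsection{Quantized Fourier transform}

Write $A=V/\Lambda$. Since $V=H^1(\hA,\OO)$, the bivector $\Pi\in\bigwedge^2V$ defines a class $B_\Pi\in H^2(\hA,\OO)$. By definition, $\sigma_\Pi=\overline{B_\Pi}$.

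\begin{thm}[\cite{BBP}]\label{BBP-thm}
There is a cocycle $B$, whose class is $cB_\Pi$ with $c\in\C^*$, and an $R$-linear exact equivalence
$$\Phi:D^b(\hA,B)\to D^b(A,\Pi)$$
such that $\Phi(G)_0\simeq F(G_0)$ for all $G$.
\end{thm}

The constant $c$ depends on normalizations and will play no role. For the reader's convenience we recall the kernel. Over a small open set $U_i\subset\hA$, the Poincar\'e bundle is given by a holomorphic family of characters $\rho_i:\Lambda\to\OO(U_i)^*$. It is deformed by the sheaf of those $f\in\OO_{V\times U_i}\hh$ that satisfy $f(z+\lambda)=\rho_i(\lambda)f(z)$. On the overlaps $\rho_i/\rho_j=e^{\ell_{ij}}|_\Lambda$, where $(\ell_{ij})$ is the cocycle with values in $V^*\otimes\OO$ that defines the universal vector extension of $\hA$. The local kernels are glued by right $*$-multiplication by $e^{\ell_{ij}}$. Since $e^a*e^b=e^{h\Pi(a,b)/2}e^{a+b}$ for $a,b\in V^*$, the result is twisted by $\pm\frac12\Pi(\ell_{ij},\ell_{jk})$. Integral transforms preserve coherence and commute with reduction modulo $h$ by \cite[Sec.\ 3.1, 3.2]{KS}. That such a transform is an equivalence whenever its reduction is one is also proved in \cite{Petit}.

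From now on $B$ denotes the cocycle of Theorem \ref{BBP-thm}.

\subsection{Isotropic subvarieties}

An irreducible subvariety $Z\subset\hA$ is called {\it isotropic} if $\sigma_\Pi$ restricts to zero on its smooth locus, or equivalently on a resolution $\widetilde Z$. A closed subset is isotropic if all its components are. Every irreducible subvariety of $Z$ is dominated by a subvariety of $\widetilde Z$, so closed subsets of isotropic sets are isotropic. If $Z$ is irreducible of dimension $e\ge 2$ and $\omega$ is a K\"ahler form, then
\begin{equation}\label{pos-eq}
\int_Z\sigma_\Pi\wedge\overline{\sigma_\Pi}\wedge\omega^{e-2}\ge 0,
\end{equation}
with equality if and only if $Z$ is isotropic. Indeed, the integrand is a positive multiple of the squared norm of $\sigma_\Pi|_Z$ times the volume form. It follows that $Z$ is isotropic if and only if $B_\Pi\cup[Z]=0$.

\begin{prop}\label{d=1-prop}
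One has $d(\Pi)=1$ in each of the following cases:

\noindent
(i) $\Pi$ lies outside a certain countable union of proper linear subspaces of $\bigwedge^2V$;

\noindent
(ii) the space of Hodge classes in $H^4(A,\Q)$ is one-dimensional and $\Pi\neq 0$;

\noindent
(iii) $A$ is simple and $\Pi=u\wedge v\neq 0$.
\end{prop}

\begin{proof}
We have to exclude isotropic irreducible surfaces $Z$.

\noindent
(i) There are countably many classes $[Z]$. For each of them the linear condition $B_\Pi\cup[Z]=0$ on $\Pi$ is nontrivial, since some holomorphic $2$-form on $\hA$ is nonzero on $Z$.

\noindent
(ii) Here $[Z]$ is a positive multiple of $H^{g-2}$ for an ample class $H$. Hence $B_\Pi\cup[Z]\neq 0$ by the hard Lefschetz theorem.

\noindent
(iii) We have $\sigma_\Pi=\bar u\wedge\bar v$. Since $\hA$ is simple, no nonzero holomorphic $1$-form on it restricts to zero on a curve. In particular, $\bar u$ and $\bar v$ are linearly independent on $\widetilde Z$. If $Z$ is isotropic, then by the Castelnuovo-de Franchis theorem both forms are pulled back under a map from $\widetilde Z$ to a curve. So they vanish on the image in $\hA$ of a general fiber, which is a contradiction.
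\end{proof}

\begin{prop}\label{supp-prop}
The support of a flat module $G\in\Coh(\hA,B)$ is isotropic.
\end{prop}

\begin{proof}
The extensions of $\OO_{U_i}$-modules
$$0\to G_0|_{U_i}\xrightarrow{\ h\ } G_i/h^2G_i\to G_0|_{U_i}\to 0$$
are identified on the overlaps by the maps $\phi_{ij}$, so they define a global section $s$ of $\underline{\Ext}^1(G_0,G_0)$. In the local-to-global spectral sequence, $d_2(s)\in H^2(\hA,\underline{\Hom}(G_0,G_0))$ is the obstruction to gluing these extensions. It is represented by $\pm B_{ijk}\cdot\id$. Therefore $B_\Pi\cdot\id=0$ in $\Ext^2(G_0,G_0)$.

The class $\ch_p(G_0)$ is a constant multiple of the trace of the $p$th power of the Atiyah class, and the trace is linear over $H^*(\hA,\OO)$ (see \cite[Sec.\ 10.1]{HL}). Hence
$$B_\Pi\cup\ch_p(G_0)=0\quad\text{for all }p.$$
Let $e$ be the dimension of the support. Then $\ch_{g-e}(G_0)=\sum m_j[Z_j]$, where $Z_j$ are the components of dimension $e$ and $m_j>0$. If $e\le 1$ there is nothing to prove. Otherwise \eqref{pos-eq} shows that each $Z_j$ is isotropic.

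Now let $Z$ be any component of the support, and let $c$ be its codimension. The complex $G^\vee=R\underline{\Hom}(G,\OO_{\hA}\hh)$ belongs to $D^b(\hA,-B)$, and its reduction is $R\underline{\Hom}(G_0,\OO_{\hA})$. Let $G'$ be the quotient of $\uH^c(G^\vee)$ by its $h$-torsion. By Lemma \ref{Nak-lem}(i), the support of $G'$ lies in that of $\underline{\Ext}^c(G_0,\OO)$, so it has codimension $\ge c$. Near a general point of $Z$ the sheaf $G_0$ is Cohen-Macaulay of codimension $c$, so by the same lemma $G^\vee[c]$ is a nonzero flat module there. Thus $Z$ is a component of maximal dimension of the support of $G'$. It remains to apply the first part of the proof to $G'$.
\end{proof}

\subsection{Quantizable objects for an arbitrary bivector}

\begin{thm}\label{general-thm}
Let $\Pi$ be any constant bivector, and let $d=d(\Pi)$.

\noindent
(i) The classes of quantizable objects form the subgroup of $K_0(A)$ generated by the Fourier-Mukai transforms of coherent sheaves with isotropic support.

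\noindent
(ii) After inverting $h$, the functor $\Phi$ sends modules to complexes with cohomology in degrees $[0,d]$, and $\Phi^{-1}$ sends modules to complexes with cohomology in degrees $[-d,0]$.

\noindent
(iii) The support of a nonzero quantizable sheaf $\FF$ has codimension $\le d$. If equality holds, then $\ch(\FF)=(-1)^dF([Z])$ for an effective $d$-cycle $Z$ with isotropic support.
\end{thm}

\begin{proof}
(i) These classes form a subgroup, since we can take direct sums and shifts. Let $M\in D^b(A,\Pi)$, and let $G^i$ be a lattice in $\uH^i(\Phi^{-1}M)$. Then $[M_0]=\sum(-1)^i[F(G^i_0)]$, and each $G^i_0$ has isotropic support by Proposition \ref{supp-prop}.

Conversely, let $Z$ be irreducible and isotropic, and let $f:\widetilde Z\to\hA$ be its resolution. The class of $f^*B$ vanishes, so there is an $f^*B$-twisted invertible module $N$ on $\widetilde Z$ with $N_0=\OO_{\widetilde Z}$. The complex $Rf_*N$ is cohomologically complete and has the coherent reduction $Rf_*\OO_{\widetilde Z}$, so it lies in $D^b(\hA,B)$ by \cite[Sec.\ 1.5, 1.6]{KS}. Hence $F(Rf_*\OO_{\widetilde Z})$ is quantizable. The difference $[Rf_*\OO_{\widetilde Z}]-[\OO_Z]$ is supported on an isotropic set of smaller dimension, and we conclude by induction on the dimension.

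\noindent
(ii) Let $G$ be a flat twisted module. By Proposition \ref{supp-prop}, the support of $G_0$ has dimension $\le d$, so $F(G_0)$ lives in degrees $[0,d]$. By Lemma \ref{Nak-lem}(i), so does $\Phi(G)$. Thus, after inverting $h$ we have $\Phi(D^{\le 0})\subset D^{\le d}$ and $\Phi(D^{\ge 0})\subset D^{\ge 0}$. Passing to orthogonals, we get $\Phi^{-1}(D^{\ge d+1})\subset D^{\ge 1}$ and $\Phi^{-1}(D^{\le -1})\subset D^{\le -1}$, which is the second assertion.

\noindent
(iii) Let $M$ be a quantization of $\FF$, and let $c$ be the codimension of the support. The functor $F^{-1}$ is an integral transform whose kernel is a line bundle placed in degree $-g$. So $F^{-1}(\FF)$ lives in degrees $\le -c$, and hence so does $\Phi^{-1}(M)$. Since $M$ is flat and nonzero, it remains nonzero after inverting $h$. Now (ii) gives $c\le d$.

If $c=d$, then $\Phi^{-1}(M)\simeq G[d]$ after inverting $h$, with $G$ a flat module. Thus $\ch(\FF)=(-1)^dF(\ch(G_0))$. The left side has no component in $H^{2k}$ for $k<d$, and the right side has none for $k>d$. So we can take for $Z$ the $d$-dimensional cycle of $G_0$.
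\end{proof}

\begin{rem}
Suppose $\Pi$ is nondegenerate. Then $\sigma_\Pi$ is symplectic, so $d(\Pi)\le g/2$. By (iii), if a nonzero sheaf with Lagrangian support in $A$ is quantizable, then the class of its support cycle is, up to sign, the Fourier transform of an effective Lagrangian cycle on $\hA$.
\end{rem}

\section{Classification of modules}

\subsection{Untwisting along all curves}

Let $\Coh_{\le 1}(\hA,B)$ and $D^b_{\le 1}(\hA,B)$ be the full subcategories of objects with support of dimension $\le 1$. The class of $B$ vanishes on each one-dimensional subscheme. The point of the next result is that the trivializations can be chosen compatibly on all such subschemes at once.

\begin{prop}\label{untwist-prop}
There is an $R$-linear equivalence
$$T:\Coh_{\le 1}(\hA,0)\to\Coh_{\le 1}(\hA,B)$$
such that $T(G)/hT(G)\simeq G/hG$.
\end{prop}

\begin{proof}
The closed subschemes $Z\subset\hA$ of dimension $\le 1$ form a directed set under inclusion. Consider the double complex
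$$C^{p,q}=\prod_{Z_0\subset\ldots\subset Z_p}\check C^q(\cU,\OO_{Z_0}),$$
where one differential is the \v Cech differential $\delta$ and the other is the standard differential computing the derived functors of $\varprojlim$. The cohomology of $\delta$ is $\prod H^q(Z_0,\OO_{Z_0})$, which vanishes for $q\ge 2$.

Fix $q$. Since the spaces $H^q(Z,\OO_Z)$ are finite-dimensional, the resulting complex in the $p$-direction is dual to the complex with terms
$$\bigoplus_{Z_0\subset\ldots\subset Z_p}H^q(Z_0,\OO_{Z_0})^*.$$
The latter computes the derived functors of $\varinjlim_Z H^q(Z,\OO_Z)^*$. Filtered colimits are exact, so both complexes are exact for $p>0$. It follows that the total complex of $C^{\bullet,\bullet}$ has no cohomology in degree $2$.

The element $(B|_Z)_Z\in C^{0,2}$ is a cocycle of the total complex, so it is a coboundary. This means that there are cochains $b_Z\in\check C^1(\cU,\OO_Z)$, and $c_{Z'Z}\in\check C^0(\cU,\OO_{Z'})$ for $Z'\subset Z$, such that
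\begin{equation}\label{bc-eq}
\delta b_Z=B|_Z,\qquad b_Z|_{Z'}-b_{Z'}=\delta c_{Z'Z},\qquad c_{Z''Z}=c_{Z''Z'}+c_{Z'Z}|_{Z''}.
\end{equation}

Let $N\in\Coh_{\le 1}(\hA,0)$ be killed by a power of $h$. Then $N$ is coherent over $\OO_{\hA}$, so it is a module over $\OO_Z$ for some $Z$. Define $T_Z(N)$ by gluing the modules $N|_{U_i}$ with the maps $\exp(hb_{Z,ij})$. By the first equation in \eqref{bc-eq}, this is a $B$-twisted module. If $N$ is a module over $\OO_{Z'}$ with $Z'\subset Z$, then by the second equation the maps $\exp(hc_{Z'Z,i})$ give a natural isomorphism between $T_Z(N)$ and $T_{Z'}(N)$. By the third equation these isomorphisms are transitive. So the functors $T_Z$ define one $R$-linear functor $T$ on modules killed by a power of $h$. It is the identity on modules killed by $h$.

A twisted module of dimension $\le 1$ killed by a power of $h$ is also a module over some $\OO_Z$, because the gluing maps are $\OO$-linear. Thus the cochains $-b_Z$ and $-c_{Z'Z}$ define an inverse of $T$. Being an $R$-linear equivalence, $T$ preserves adic systems, and we extend it to all modules by $T(G)=\varprojlim T(G/h^nG)$.
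\end{proof}

\begin{lem}\label{real-lem}
The natural functor $D^b(\Coh_{\le 1}(\hA,B))\to D^b_{\le 1}(\hA,B)$ is an equivalence. The same holds with $B$ replaced by $0$.
\end{lem}

\begin{proof}
By \cite[Prop.\ 3.1.16]{BBD}, it suffices to check the following. Given $G,G'\in\Coh_{\le 1}(\hA,B)$ and a morphism $\xi:G\to G'[n]$ with $n>0$, there is an embedding $G'\to G''$ in $\Coh_{\le 1}(\hA,B)$ that kills $\xi$.

Let $Z$ be the union of the supports of $G$ and $G'$. As in the proof of \cite[Thm.\ 1.2.1]{P}, we can cover $Z$ by two affine open sets. Their union $U$ satisfies $H^2(U,\OO)=0$, so the twist is trivial on $U$. Restriction to $U$ and extension by zero then give a t-exact equivalence between twisted and untwisted complexes supported on $Z$. So we may assume that $B=0$, provided we find $G''$ supported on $Z$.

Now $G$ and $G'$ are coherent sheaves on the noetherian scheme $\hA_R$. The quasicoherent injective hull $I$ of $G'$ has the same support as $G'$, and $\xi$ maps to zero in $\Ext^n(G,I)$. Since $I$ is the filtered union of its coherent subsheaves containing $G'$, one of these subsheaves kills $\xi$.
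\end{proof}

Thus $T$ extends to a t-exact equivalence $D^b_{\le 1}(\hA,0)\simeq D^b_{\le 1}(\hA,B)$. Next, restriction to the generic fiber gives an equivalence
$$D^b_{\le 1}(\hA,0)_K\simeq D^b_{\le 1}(\hA_K).$$
Indeed, it is fully faithful by flat base change. Its image contains every sheaf of dimension $\le 1$, since a flat extension of such a sheaf to $\hA_R$ has special fiber of dimension $\le 1$. Therefore, for every $\Pi$ we obtain a fully faithful exact functor
$$\Phi_\Pi=\Phi\circ T:D^b_{\le 1}(\hA_K)\to D^b(A,\Pi)_K.$$
It deforms $F$ in the following sense: if $G$ is a flat sheaf on $\hA_R$ with fibers of dimension $\le 1$, then $\Phi_\Pi(G_K)$ is represented by the quantization $\Phi(T(G))$ of $F(G_0)$.

\begin{thm}\label{equiv-thm}
The functor $\Phi_\Pi$ is an equivalence if and only if $d(\Pi)=1$.
\end{thm}

\begin{proof}
Assume that $d(\Pi)=1$. By Proposition \ref{supp-prop}, every flat twisted module lies in $\Coh_{\le 1}(\hA,B)$. So the full triangulated subcategory $D^b_{\le 1}(\hA,B)_K$ of $D^b(\hA,B)_K$ contains the heart up to isomorphism, and its inclusion is an equivalence. It remains to use Theorem \ref{BBP-thm}.

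If $d(\Pi)\ge 2$, then Theorem \ref{general-thm}(i), applied to an isotropic surface, gives a quantizable object with $\ch_2\neq 0$. All objects in the image of $\Phi_\Pi$ have $\ch_2=0$.
\end{proof}

\subsection{The abelian category}\label{heart-sec}

We first recall the classical picture. If $G$ is a sheaf of dimension $\le 1$ on $\hA$, then by base change $F(G)$ is locally a complex of vector bundles in degrees $0$ and $1$. In particular, $F^0(G)$ is torsion free.

For a class $\beta\in H^{2g-2}(\hA,\Q)$ we define the {\it dual class} by $\beta^\vee=-F(\beta)\in H^2(A,\Q)$. Suppose $\beta$ is the class of a nonzero effective cycle $\sum C_j$, where the curves $C_j$ are irreducible and may repeat. Choose a line bundle without cohomology on the normalization of each $C_j$, and let $G_\beta$ be the direct sum of their push-forwards to $\hA$. The two-term complex $F(G_\beta)$ is exact at the origin. Hence
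\begin{equation}\label{F-beta-eq}
\FF_\beta:=F(G_\beta)[1]
\end{equation}
is a nonzero torsion sheaf of projective dimension one, and $c_1(\FF_\beta)=\beta^\vee$. Such a sheaf is pure of codimension one, so $\beta^\vee$ is the class of a nonzero effective divisor.

For a sheaf $G$ of dimension $\le 1$ on $\hA_K$, let $\beta(G)$ be the class of the $1$-cycle of the special fiber of a flat extension of $G$. This class is effective, and
\begin{equation}\label{ch-eq}
\rk\Phi_\Pi(G)=\chi(G),\qquad c_1(\Phi_\Pi(G))=-\beta(G)^\vee.
\end{equation}

\begin{thm}\label{heart-thm}
Assume that $d(\Pi)=1$, and let $G$ be a sheaf of dimension $\le 1$ on $\hA_K$.

\noindent
(i) One has $\Phi^0_\Pi(G)=0$ if and only if every subsheaf of $G$ has $\chi\le 0$.

\noindent
(ii) One has $\Phi^1_\Pi(G)=0$ if and only if every nonzero quotient of $G$ has $\chi>0$.

\noindent
(iii) For $X\in D^b_{\le 1}(\hA_K)$, the object $\Phi_\Pi(X)$ lies in $\Coh(A,\Pi)_K$ if and only if $\uH^iX=0$ for $i\neq -1,0$, the sheaf $\uH^{-1}X$ is as in (i), and the sheaf $\uH^0X$ is as in (ii).
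\end{thm}

\begin{proof}
By Theorem \ref{general-thm}(ii), only $\Phi^0_\Pi$ and $\Phi^1_\Pi$ can be nonzero on sheaves. So the first of these functors is left exact and the second is right exact. We need two observations.

First, if $\Phi^0_\Pi(G)\neq 0$ then it has positive rank. Indeed, let $\widetilde G$ be a flat extension of $G$, and let $N=\uH^0\Phi(T(\widetilde G))$. By Lemma \ref{Nak-lem}(i), $N$ is flat. By \eqref{red-seq}, the nonzero sheaf $N/hN$ embeds into the torsion free sheaf $F^0(\widetilde G_0)$.

Second, there is an exact sequence of sheaves
\begin{equation}\label{tors-seq}
0\to G'\to G\to G''\to 0
\end{equation}
with $\Phi_\Pi(G')\simeq\Phi^0_\Pi(G)$ and $\Phi_\Pi(G'')\simeq\Phi^1_\Pi(G)[-1]$. To see this, define complexes $G'$ and $G''$ by these formulas, using Theorem \ref{equiv-thm}. They fit into an exact triangle $G'\to G\to G''\to G'[1]$. By Theorem \ref{general-thm}(ii), $G'$ lives in degrees $[-1,0]$ and $G''$ lives in degrees $[0,1]$. The long exact sequence of cohomology gives $\uH^{-1}G'=0$ and $\uH^1G''=0$, as required.

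\noindent
(i) If $\Phi^0_\Pi(G)=0$, then $\Phi^0_\Pi$ vanishes on every subsheaf $H\subset G$. By \eqref{ch-eq}, we get $\chi(H)=-\rk\Phi^1_\Pi(H)\le 0$. If $\Phi^0_\Pi(G)\neq 0$, then the subsheaf $G'$ in \eqref{tors-seq} has $\chi(G')=\rk\Phi^0_\Pi(G)>0$.

\noindent
(ii) If $\Phi^1_\Pi(G)=0$, then $\Phi^1_\Pi$ vanishes on every quotient $H$ of $G$. For $H\neq 0$ this forces $\Phi^0_\Pi(H)\neq 0$, so $\chi(H)=\rk\Phi^0_\Pi(H)>0$. If $\Phi^1_\Pi(G)\neq 0$, then $G''$ is a nonzero quotient with $\chi(G'')=-\rk\Phi^1_\Pi(G)\le 0$.

\noindent
(iii) We have exact sequences
\begin{equation}\label{two-row-eq}
0\to\Phi^1_\Pi(\uH^{i-1}X)\to\uH^i\Phi_\Pi(X)\to\Phi^0_\Pi(\uH^iX)\to 0.
\end{equation}
So $\Phi_\Pi(X)$ is a module if and only if $\Phi^0_\Pi(\uH^iX)=0$ for $i\neq 0$ and $\Phi^1_\Pi(\uH^iX)=0$ for $i\neq -1$. A sheaf killed by both functors is zero, and the assertion follows.
\end{proof}

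\subsection{Semistability}\label{stab-sec}

Assume that $d(\Pi)=1$, and fix an ample class $L$ on $A$. For a nonzero $M\in\Coh(A,\Pi)_K$ and a nonzero sheaf $G$ of dimension $\le 1$ on $\hA_K$, set
$$\mu(M)=\frac{c_1(M)\cdot L^{g-1}}{\rk M},\qquad \mu(G)=\frac{\chi(G)}{\beta(G)^\vee\cdot L^{g-1}}.$$
The denominators are nonnegative integers. When a denominator vanishes the numerator is positive (for $M$ this follows from Theorem \ref{general-thm}(iii)), and the slope is $+\infty$. An object is {\it semistable} if it has no subobject of larger slope. The second denominator is proportional to the degree of $G$ in the polarization dual to $L$. So on $\hA_K$ this is the usual notion, and Harder-Narasimhan filtrations exist. For $\chi(G)=0$ it does not depend on $L$. We use the conventions $-1/0=+\infty$ and $-1/(+\infty)=0$.

\begin{thm}\label{stab-thm}
The functor $\Phi_\Pi$ for $\mu>0$, and the functor $\Phi_\Pi[1]$ for $\mu\le 0$, is an equivalence from the category of semistable sheaves of slope $\mu$ to the category of semistable modules of slope $-1/\mu$.
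\end{thm}

\begin{proof}
Let $\cS(-1/\mu)$ be the image of the semistable sheaves of slope $\mu$ under the functor in the statement. By Theorem \ref{heart-thm} and \eqref{ch-eq}, $\cS(\nu)$ consists of modules of slope $\nu$. The map $\mu\mapsto-1/\mu$ is increasing from $(0,+\infty]$ onto $(-\infty,0]$, and from $(-\infty,0]$ onto $(0,+\infty]$. Hence
\begin{equation}\label{Hom-van-eq}
\Hom(\cS(\nu),\cS(\nu'))=0\quad\text{for }\nu>\nu'.
\end{equation}
Indeed, for $\nu>0\ge\nu'$ these are groups $\Ext^{-1}$ between sheaves. In the other cases they are groups of maps from a semistable sheaf to one of smaller slope.

By Theorem \ref{heart-thm}(iii), every module $M$ fits into an exact sequence
$$0\to\Phi_\Pi(G^-)[1]\to M\to\Phi_\Pi(G^+)\to 0,$$
where all the Harder-Narasimhan slopes of $G^-$ are $\le 0$ and all those of $G^+$ are $>0$. The Harder-Narasimhan filtrations of $G^\pm$ then give a filtration $0=M^0\subset M^1\subset\ldots\subset M^n=M$ with $M^i/M^{i-1}\in\cS(\nu_i)$ and $\nu_1>\ldots>\nu_n$. Note that $\nu_1\ge\mu(M)$, with equality only if $n=1$.

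Thus, if $M$ is semistable then $n=1$ and $M\in\cS(\mu(M))$. Conversely, let $M\in\cS(\nu)$, and let $N\subset M$ be a nonzero subobject. The first step $N^1$ of the filtration of $N$ embeds into $M$. By \eqref{Hom-van-eq}, we get $\mu(N)\le\mu(N^1)\le\nu$. So $M$ is semistable.
\end{proof}

Every nonzero module of rank $0$ is semistable of slope $+\infty$. So the case $\mu=0$ gives the following result, which completes the proof of Theorem B.

\begin{cor}\label{torsion-cor}
The functor $\Phi_\Pi[1]$ is an equivalence from the category of semistable one-dimensional sheaves with $\chi=0$ on $\hA_K$ to the category of modules of rank $0$. The latter category is of finite length, and its simple objects correspond to the stable sheaves.
\end{cor}

\section{Theta divisors}

Throughout this section we assume that $d(\Pi)=1$.

\subsection{Theta divisors of semistable sheaves}

Let $G$ be a sheaf of dimension $\le 1$ on the complex variety $\hA$. Then $F(G)$ has at least one quantization, namely $\Phi(T(G_R))$, where $G_R$ is the constant family.

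\begin{thm}\label{theta-thm}
Let $G$ be a one-dimensional sheaf on $\hA$ with $\chi(G)=0$, and let $\beta$ be the class of its cycle. Then $G$ is semistable if and only if $\uH^0(Q)=0$ for every quantization $Q$ of $F(G)$. In this case the quotient of $\uH^1(Q)$ by its $h$-torsion is supported on a divisor, and the cycle of its reduction has class $\beta^\vee$.
\end{thm}

\begin{proof}
Assume that $G$ is semistable, and let $Q$ be a quantization of $F(G)$. By Lemma \ref{Nak-lem}(i) and Proposition \ref{untwist-prop}, $Q=\Phi(T(\widetilde G))$ for a flat sheaf $\widetilde G$ on $\hA_R$ with special fiber $G$. A subsheaf of $\widetilde G_K$ extends to a subsheaf of $\widetilde G$ with flat quotient, so it specializes to a subsheaf of $G$ and has $\chi\le 0$. By Theorem \ref{heart-thm}(i), $\uH^0(Q)$ is $h$-torsion. It is also flat, so it is zero.

Let $M$ be the quotient of $\uH^1(Q)$ by its $h$-torsion. By \eqref{ch-eq}, $\rk M=0$ and $c_1(M)=\beta^\vee$. It remains to see that the support of $M$ has no component of codimension $c\ge 2$. If it had one, then as in the proof of Proposition \ref{supp-prop}, the flat quotient of $\underline{\Ext}^c(M,\cA_\Pi)$ would be a nonzero module with support of codimension $c$. This is a module over $\cA_\Pi^{op}=\cA_{-\Pi}$, so we get a contradiction with Theorem \ref{general-thm}(iii).

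Conversely, if $G$ is not semistable then it has a subsheaf with $\chi>0$. Then so does $G_K$, and $Q=\Phi(T(G_R))$ has $\uH^0(Q)\neq 0$ by Theorem \ref{heart-thm}(i).
\end{proof}

For example, let $(A,\theta)$ be the Jacobian of a curve $C$, let $i:C\to\hA$ be an Abel-Jacobi map, and let $E$ be a semistable bundle of rank $r$ and slope $g-1$ on $C$. The fibers of $F(i_*E)$ compute $H^*(C,E\otimes\xi)$ for $\xi\in A$. The theorem attaches to each quantization of this complex an effective divisor of class $r\theta$. If $E$ has a theta divisor, then $\uH^1(Q)$ is flat and we recover that divisor. Otherwise the excess cohomology is absorbed by the $h$-torsion of $\uH^1(Q)$.

\subsection{Effective curve classes and Jacobians}

Let $\theta$ be a principal polarization on $A$, and let $\hat\theta$ be the dual polarization on $\hA$. Mukai's formula $F(e^{\hat\theta})=e^{-\theta}$ shows that $\beta^\vee=\theta$ exactly when $\beta$ is the minimal class $\hat\theta^{g-1}/(g-1)!$. We use the Matsusaka-Ran criterion (see \cite[Thm.\ 11.8.1]{BL}): if the minimal class is represented by an effective cycle, then the components of this cycle are smooth and have multiplicity one, and the polarized variety is the product of their Jacobians. Conversely, the minimal class of a product of Jacobians is effective.

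\begin{thm}\label{class-thm}
(i) A class $\gamma\in H^2(A,\Q)$ is the first Chern class of a quantizable torsion sheaf if and only if $\gamma=\beta^\vee$ with $\beta$ effective. The first Chern class of a quantizable slope-semistable torsion free sheaf has the form $\pm\beta^\vee$ with $\beta$ effective.

\noindent
(ii) Let $\theta$ be a principal polarization. There is a quantizable torsion sheaf with $c_1=\theta$ if and only if $(A,\theta)$ is a product of Jacobians.

\noindent
(iii) Assume in addition that the theta divisor is irreducible. Then the quantizable pure torsion sheaves with $c_1=\theta$ are exactly the sheaves $F(i_*N)[1]$, where $i:C\to\hA$ is the embedding of a smooth curve of minimal class and $N$ is a line bundle of degree $g-1$ on $C$.
\end{thm}

\begin{proof}
(i) The sheaf $\FF_\beta$ of \eqref{F-beta-eq} is quantizable, which gives the ``if'' part. Conversely, let $M$ be a quantization of a nonzero sheaf $\FF$ that is either torsion or slope-semistable. Then $M$ is semistable in $\Coh(A,\Pi)_K$. For a torsion sheaf this is automatic. In the other case, a subobject is represented by a submodule $M'\subset M$ with flat quotient, and then $M'_0$ is a subsheaf of $\FF$ with the same slope as $M'$. By Theorem \ref{stab-thm}, $M$ is isomorphic to $\Phi_\Pi(G)$ or to $\Phi_\Pi(G)[1]$ for a sheaf $G$, and the second case occurs if $\FF$ is torsion. It remains to use \eqref{ch-eq}.

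\noindent
(ii) This follows from (i) and the Matsusaka-Ran criterion.

\noindent
(iii) The sheaves $F(i_*N)[1]$ are quantizable. As in \eqref{F-beta-eq}, they are pure and have $c_1=\theta$, since a general twist of $N$ has no cohomology.

Conversely, let $M$ be a quantization of a pure torsion sheaf $\FF$ with $c_1(\FF)=\theta$. By Corollary \ref{torsion-cor}, $M\simeq\Phi_\Pi(G)[1]$ after inverting $h$, with $G$ semistable and $\chi(G)=0$. By Langton's theorem \cite[Thm.\ 2.B.1]{HL}, $G$ has a flat extension $\widetilde G$ with semistable special fiber. The cycle of $\widetilde G_0$ has minimal class. Since the polarization is indecomposable, this cycle is a single smooth curve $C$ of genus $g$. As $\widetilde G_0$ is pure with $\chi=0$, it has the form $i_*N$ with $\deg N=g-1$.

Set $\FF'=F(i_*N)[1]$. The modules $M$ and $\Phi(T(\widetilde G))[1]$ are lattices in the same object, so $[\FF]=[\FF']$ in $K_0(A)$. By Lemma \ref{Nak-lem}(ii), there is a nonzero map $\FF\to\FF'$. Both sheaves are pure of generic length one on the same irreducible divisor, so this map is injective. Since their Hilbert polynomials agree, it is an isomorphism.
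\end{proof}

The sheaves in (iii) are the ones used in \cite{BP} to prove the Torelli theorem. Finally, we note what our results give for the standard NC-smooth thickening $A^{NC}$ considered in \cite{PT} and \cite{P}.

\begin{cor}\label{NC-cor}
Suppose $E\in D^b(A)$ extends to a bounded complex of vector bundles on $A^{NC}$. Then the class of $F^{-1}(E)$ in $K_0(\hA)$ is an integral combination of classes of sheaves of dimension $\le 1$. If $E$ is a torsion sheaf and $c_1(E)$ is a principal polarization, then $(A,c_1(E))$ is a product of Jacobians.
\end{cor}

\begin{proof}
Choose $\Pi$ with $d(\Pi)=1$. By \cite[Prop.\ 2.2.2]{P}, there is a homomorphism $\OO_A^{NC}\to\cA_\Pi$ lifting the identity of $\OO_A$. Extension of scalars shows that $E$ is quantizable, so we can apply Theorems \ref{general-thm}(i) and \ref{class-thm}(ii).
\end{proof}

Together with \cite[Thm.\ 1.3.1]{P}, this gives Conjecture A of \cite{P}. It gives Conjecture B of \cite{P} only at the level of $K_0$.

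\subsection{Example with Raynaud's bundles}\label{example-sec}

Theorem A does not say that the Fourier-Mukai transform of a quantizable sheaf is supported on a curve. For abelian surfaces, \cite[Ex.\ 2.2.4]{P} shows that this can fail. The next result shows that it fails on every Jacobian.

Let $A$ be the Jacobian of a curve $C$ of genus $g\ge 2$, and let $i:C\to\hA$ be an Abel-Jacobi map. By \cite{Raynaud}, there is a semistable bundle of slope $g-1$ on $C$ without a theta divisor. One of its stable factors $E$ then has no theta divisor either, so that $F^0(i_*E)\neq 0$.

\begin{prop}
Let $M$ be any lattice in the module $\Phi_\Pi(i_*E_K)[1]$. Then $\FF=M_0$ is a quantizable torsion sheaf, and the support of $F^{-1}(\FF)$ has dimension $\ge 2$.
\end{prop}

\begin{proof}
The first assertion follows from Corollary \ref{torsion-cor}. Suppose that $X=F^{-1}(\FF)$ has support of dimension $\le 1$. Then the sequences \eqref{two-row-eq} hold with $F$ in place of $\Phi_\Pi$. Since $\FF$ is torsion and the sheaves $F^0(\uH^iX)$ are torsion free, we get $F^0(\uH^iX)=0$ for all $i$, and $F^1(\uH^iX)=0$ for $i\neq -1$. Hence $X=G[1]$ for a sheaf $G$ with $F^0(G)=0$. In particular, all subsheaves of $G$ have $\chi\le 0$.

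By Lemma \ref{Nak-lem}(i), $\Phi^{-1}(M)[-1]$ is a flat twisted module with reduction $G$. It is a lattice in the same object as $T(i_*E_R)$. By Lemma \ref{Nak-lem}(ii), there is a nonzero map $i_*E\to G$. Since $E$ is stable, its nonzero proper quotients have $\chi>0$, so this map is injective. But then $F^0(i_*E)\subset F^0(G)=0$, which is a contradiction.
\end{proof}

\end{document}
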